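\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ep}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\risk}{\mathfrak R}
\newcommand{\op}{\mathrm{op}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\clip}{clip}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{Minimax rates for network moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Inference on a network moment is usually based on counting copies of the motif. This needs a fairly dense network, and the requirement grows with the motif. We show that the requirement comes from counting and is not intrinsic to the problem. Consider a graphon model with $n$ nodes and edge probabilities at most $d/n$. Over a class containing positive definite, low-rank and smooth graphons, we determine the minimax rate for every connected motif and every $1\le d\le n$. It is $n^{-1/2}+d^{-g/2}$, where $g$ is the length of the shortest cycle in the motif, and it is attained in polynomial time. The threshold for root-$n$ inference is therefore $d\asymp n^{1/g}$. Above it we construct asymptotically exact confidence intervals, which remain valid when the network contains no copy of the motif.

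With no assumption on the graphon beyond boundedness, we show that every moment can be estimated at rate $n^{-1/2}+d^{-1}\log(2d)$. For $d\le n^{1/3}$ this is optimal, up to the logarithm, for every motif with two triangles sharing an edge, including all cliques on four or more nodes. The main new tool is a second-order counting lemma.
\end{abstract}

\section{Introduction}

\subsection{Overview}

A \emph{network moment} measures how often a population of networks produces a given small graph, the \emph{motif}. Moments determine an exchangeable network model, and since Bickel, Chen and Levina \cite{BCL} they have been standard targets of nonparametric network inference. For a connected motif $R$ with nodes $1,\dots,r$ and edge set $\mathcal E$ of size $s\ge1$, the moment of a graphon $f$ is
\[
t(R,f):=\int_{[0,1]^r}\prod_{ab\in\mathcal E}f(x_a,x_b)\,dx_1\cdots dx_r .
\]
We observe one network on $n$ nodes with edge probabilities $\rho f(X_i,X_j)$, and we write $d:=n\rho$ for the scale of its degrees.

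The usual estimator is the rescaled number of copies of $R$. Its distribution is well understood, through normal limits \cite{BCL,CCCB}, bootstraps \cite{BB,GS,LLS} and the Edgeworth expansions of Zhang and Xia \cite{ZX}. All these results need many copies of $R$. For cyclic motifs, \cite{ZX} assumes $\rho\gg n^{-2/r}$ and points out the absence of guarantees below that level. The theory has since been extended to the sparsity at which copies disappear \cite{CCCB}, and counting can go no further. This is a serious restriction: a five-node clique does not appear until $d$ is of order $\sqrt n$. We therefore ask:
\begin{center}
\emph{How accurately can any method estimate a moment of a sparse network?}
\end{center}
The answer involves one feature of the motif and two classes of graphons.

\begin{defn}[Girth and diamond]
The \emph{girth} $g$ of $R$ is the length of its shortest cycle. For a tree we put $g=\infty$, $d^{-g/2}=0$ and $n^{1/g}=1$. A \emph{diamond} consists of two triangles sharing an edge. The clique on $r$ nodes is $K_r$.
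\end{defn}

\begin{defn}[Graphon classes]
Let $\G$ be the set of all symmetric measurable $f:[0,1]^2\to[0,1]$. For $\Gamma\ge1$, let $\G_\Gamma$ be the set of $f\in\G$ that can be written as $f(x,y)=\langle\varphi(x),\psi(y)\rangle$, where $\varphi,\psi$ take values in the ball of radius $\sqrt\Gamma$ of a Hilbert space. The minimax risk over a class $\mathcal C$ is
\[
\risk(\mathcal C):=\inf_{\hat t}\sup_{f\in\mathcal C}\big\{\ep(\hat t-t(R,f))^2\big\}^{1/2}.
\]
\end{defn}

\begin{thm}[Summary of main results]
Let $R$ be connected and $1\le d\le n$. Then
\begin{equation}\label{eq:girth}
\risk(\G_\Gamma)\asymp n^{-1/2}+d^{-g/2},
\end{equation}
and this rate is attained in polynomial time without knowing $\Gamma$. Over all graphons,
\begin{equation}\label{eq:universal}
\risk(\G)\lesssim n^{-1/2}+\frac{\log(2d)}d .
\end{equation}
If $R$ contains a diamond and $d\le n^{1/3}$, then $\risk(\G)\gtrsim1/d$.
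\end{thm}

\subsection{Our contributions}

First, \eqref{eq:girth} solves the estimation problem over $\G_\Gamma$, up to constants, for all connected motifs. The size and edge density of the motif, which govern the behavior of counts, do not affect the rate. Every clique is as easy as a triangle.

Second, \eqref{eq:universal} is a rate for every motif with no structural assumption on the graphon. It roughly squares the term $d^{-1/2}$ that follows from optimal graphon estimation, and its exponent cannot be improved. The lower bound also shows that \eqref{eq:girth} is false over $\G$, so some restriction on the graphon is needed there.

Third, we locate the threshold for root-$n$ inference over $\G_\Gamma$. When $n^{1/g}\ll d\ll n$, our estimator is asymptotically equivalent to the U-statistic of an oracle who knows all edge probabilities. When $d\ll n^{1/g}$, confidence intervals of length $O(n^{-1/2})$ do not exist. For $K_r$ the threshold is $n^{1/3}$, whereas counting needs $n^{1-2/r}$.

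\subsection{Paper organization}

Section \ref{sec:setup} describes the model and earlier work. Section \ref{sec:main} constructs the estimator and states the main lemmas and theorems. Section \ref{sec:app} gives applications, and Section \ref{sec:disc} lists what remains open. The proofs are in the Supplement that follows.

\subsection{Notation}

Throughout, $n\ge2r$ and $1\le d\le n$. The constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $R$ and, where it appears, $\Gamma$. All sums over nodes in the following definitions are normalized. For $v\in\mathbb R^n$ and $n\times n$ matrices $M,N$,
\[
\|v\|^2:=\frac1n\sum_iv_i^2,\qquad (Mv)_i:=\frac1n\sum_jM_{ij}v_j,\qquad
\langle M,N\rangle:=\frac1{n^2}\sum_{i,j}M_{ij}N_{ij}.
\]
We write $uv$ for the entrywise product of two vectors and $u\otimes v$ for the matrix $(u_iv_j)$. With $a,b$ ranging over the \emph{sign vectors} $\{\pm1\}^n$, put
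\[
\|M\|_\square:=\max_{a,b}\langle M,a\otimes b\rangle,\qquad
\|M\|_\diamond:=\max_a\max\{\|Ma\|,\|M^Ta\|\},\qquad
\|M\|_\op:=\max_{\|v\|\le1}\|Mv\|,
\]
and $\|M\|_2:=\langle M,M\rangle^{1/2}$. Then $\|M\|_\square\le\|M\|_\diamond\le\|M\|_\op\le\|M\|_2$. For a set of edges $J$, $v(J)$ is the number of nodes it covers.

\section{Problem set up and literature review}\label{sec:setup}

\subsection{Graphon model}

Let $X=(X_1,\dots,X_n)$ be unobserved independent uniform variables on $[0,1]$, and put $F_{ij}:=f(X_i,X_j)$. We observe a symmetric matrix $A$ with zero diagonal. Given $X$, its entries $A_{ij}$, $i<j$, are independent Bernoulli$(\rho F_{ij})$. We treat $\rho$ as a known upper bound on the edge probabilities and relax this in Section \ref{sec:unknown}. The population moment $\mu_n$ of \cite{ZX} equals $r!\,\rho^st(R,f)/|\mathrm{Aut}(R)|+O(\rho^{s+1})$.

The class $\G_\Gamma$ imposes no rank, eigenvalue gap or non-degeneracy condition. Every positive semidefinite kernel with values in $[0,1]$ lies in $\G_1$, and every $k$-block model lies in $\G_{\sqrt k}$. Generalized random dot product models with bounded positions lie in some $\G_\Gamma$. So does a H\"older ball of exponent greater than $1/2$, because its sections $f(x,\cdot)$ are bounded in a Sobolev space with a bounded reproducing kernel.

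\subsection{Sample network moments}

The \emph{sample moment} is the average of $\rho^{-s}\prod_{ab\in\mathcal E}A_{i_ai_b}$ over distinct $i_1,\dots,i_r$. It is unbiased, and by the classical variance calculation \cite[Chapter 3]{JLR} its worst-case mean squared error has order
\begin{equation}\label{eq:count}
n^{-1}+\max_{\emptyset\ne J\subseteq\mathcal E}n^{|J|-v(J)}d^{-|J|}.
\end{equation}
Any subgraph with more edges than nodes thus forces $d$ to grow as a power of $n$. Chatterjee, Chatterjee, Chakraborty and Bhattacharya \cite{CCCB} prove asymptotic normality throughout the sparse range in which the count diverges. Higher-order results appear in \cite{ZX,LLS,Shao}. These papers describe a given statistic and do not address whether a better one exists in sparser networks. Motif estimation under other observation schemes is studied in \cite{KW,CKY}.

\subsection{Graphon estimation and bias correction}

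The closest general upper bound comes from graphon estimation. Klopp and Verzelen \cite{KV} show that the minimax rate for estimating $F$ in the norm $\|\cdot\|_\square$ is $d^{-1/2}$; see also \cite{BCCG}. Projecting their estimator onto matrices with entries in $[0,1]$ and applying the counting lemma \cite{Lov} gives $\risk(\G)\lesssim d^{-1/2}$. We regard this bound, and hence consistency as $d\to\infty$, as known. It gives the root-$n$ rate only for dense networks. Spectral methods for a fixed graphon of finite rank, or for its large eigenvalues, are developed in \cite{LL,ALS}. They do not give uniform rates over our classes.

We use several existing ideas. Correcting a pilot estimate by U-statistics computed on held-out data is the method of higher-order influence functions \cite{Robins}. Centered cycle counts are used for testing in \cite{BDER,JKL}. Our second-order counting lemma builds on weak regularity \cite{FK}, Maurey's sampling argument \cite{Pisier} and Hahn--Banach decompositions \cite{Gowers}. The lower bound in \eqref{eq:girth} uses the known difficulty of detecting two weak communities \cite{MNS}, which we quantify by an orthogonal expansion as in \cite{HS}. The diamond lower bound uses a variant of the high-dimensional geometric graphs of \cite{BDER}.

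\section{Minimax rates for network moments}\label{sec:main}

\subsection{Outline and core ideas}

For symmetric matrices $M,N$ and $J\subseteq\mathcal E$, define
\[
t_J(M,N):=\frac1{n^r}\sum_{i_1,\dots,i_r}\ \prod_{ab\in J}M_{i_ai_b}\prod_{ab\in\mathcal E\setminus J}N_{i_ai_b},
\qquad t(R,M):=t_{\mathcal E}(M,M).
\]
Let $t^\circ_J$ and $t^\circ$ be the corresponding averages over distinct indices. The oracle statistic is $U_n:=t^\circ(R,F)$. It has mean $t(R,f)$ and variance $O(1/n)$.

Suppose $\hat F$ is a pilot estimate of $F$, with residual $\Delta:=F-\hat F$. Then
\begin{equation}\label{eq:expand}
t(R,F)=\sum_{J\subseteq\mathcal E}t_J(\Delta,\hat F).
\end{equation}
Fresh data estimate the term $J$ with a variance like the second term of \eqref{eq:count}, but involving only subgraphs of $J$. That variance is $O(1/(nd))$ for a forest and $O(1/(nd)+d^{-g})$ for a cycle. We therefore estimate the terms in
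\[
\J:=\{J\subseteq\mathcal E:\ J\text{ is a forest, possibly empty, or a single cycle}\}
\]
and discard the others. Each discarded $J$ contains node-disjoint paths with $g$ edges in total. For $f\in\G_\Gamma$, each of these edges contributes a factor $\|\Delta\|_\op\lesssim d^{-1/2}$. The bias then has the same order $d^{-g/2}$ as the noise.

\begin{example}
For $R=K_4$, the sum \eqref{eq:expand} has 64 terms. We keep 38 forests, four triangles and three four-cycles. None of the resulting statistics requires an observed copy of $K_4$.
\end{example}

For an arbitrary graphon, the factors contributed by different edges need not multiply. Two disjoint residual edges in a clique lead to the form
\begin{equation}\label{eq:B}
B(M,N):=\frac1{n^4}\sum_{x,y,z,w}M_{xy}N_{zw}\,G^1_{xz}G^2_{yz}G^3_{xw}G^4_{yw},
\qquad |G^k_{ij}|\le1 .
\end{equation}

\begin{example}\label{ex:gauss}
Let $n$ be a large prime and $\Delta_{xy}=\cos(2\pi xy/n)$, so that $\|\Delta\|_\op\le n^{-1/2}$. Choose complex $G^k$ whose product is $\exp\{2\pi\ii\,q/n\}$, where $q=2^{-1}(x+y+z+w)^2-xy-zw$ modulo $n$. Then $B(\Delta,\Delta)$ is the average of four normalized Gauss sums, one of rank one and three of rank at least two. Its modulus has order $n^{-1/2}$. Taking real and imaginary parts gives real $G^k$ with $|B(\Delta,\Delta)|\gtrsim\|\Delta\|_\op$.
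\end{example}

Spectral control thus gains nothing from the second edge. We will instead require the residual to be nearly orthogonal to certain matrices described by $O(m)$ bits per node, for all $m$ at once. This can be achieved from the data, and it restores the second factor.

\subsection{The estimator and its decomposition}

Assign each edge of $A$ to one of two graphs $A^{(1)},A^{(2)}$ by an independent fair coin, and put $Y^{(k)}:=2A^{(k)}/\rho$. A \emph{pilot} is a symmetric matrix $\hat F\in[0,1]^{n\times n}$ computed from $A^{(1)}$. Our estimator is
\begin{equation}\label{eq:est}
\hat t:=\sum_{J\in\J}t^\circ_J\big(Y^{(2)}-\hat F,\hat F\big).
\end{equation}
Given the pilot, it can be computed in $O(n^r)$ operations.

\begin{lem}\label{lem:decomp}
For every pilot and every $f\in\G$,
\[
\hat t-U_n=\zeta-\sum_{J\notin\J}t_J(\Delta,\hat F),
\qquad\text{where}\qquad
\ep[\zeta^2\mid X]\le C\Big(\frac1{nd}+\frac\rho n+d^{-g}\Big).
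\]
\end{lem}

\subsection{Two pilots and their biases}

Put $\delta:=\sqrt{C_0/d}$, where $C_0$ is a sufficiently large absolute constant. Either pilot below is set to zero if its constraints cannot be met.

\emph{The spectral pilot.} Obtain $\tilde A$ from $A^{(1)}$ by deleting all edges at nodes of degree greater than $20d$. Let $\gamma_2(M)$ be the least $\Gamma$ such that $M_{ij}=u_i\cdot v_j$ for Euclidean vectors of length at most $\sqrt\Gamma$. This is a norm, also called the max-norm \cite{SS}. The spectral pilot solves the semidefinite program
\[
\text{minimize }\gamma_2(M)\quad\text{over symmetric }M\in[0,1]^{n\times n}\text{ with }\|M-2\tilde A/\rho\|_\op\le\delta/2 .
\]

\emph{The multiscale pilot.} For sign vectors $a_i,a_i',b_i,b_i',c_i$, $1\le i\le m$, form the space
\begin{equation}\label{eq:space}
\mathrm{span}\{(a_ib_j)\otimes(a_i'b_j'):i,j\le m\}
+\mathrm{span}\{c_i\otimes v,\ v\otimes c_i:i\le m,\ v\in\mathbb R^n\}.
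\end{equation}
Let $\mathcal V_m$ be the family of all such spaces. In the $\|\cdot\|_2$-unit sphere of each $V\in\mathcal V_m$, fix a $1/4$-net with at most $9^{\dim V}$ points. Let $\mathcal T_m$ consist of the matrices $\clip(\delta\sqrt m\,\Psi)$, where $\Psi$ ranges over these nets and $\clip$ truncates entries to $[-1,1]$. The multiscale pilot is any symmetric $M\in[0,1]^{n\times n}$ satisfying
\begin{equation}\label{eq:tests}
|\langle Y^{(1)}-M,T\rangle|\le\delta^2m/5\qquad\text{for all }m\le n\text{ and }T\in\mathcal T_m .
\end{equation}

\begin{defn}
A matrix $\Delta\in[-1,1]^{n\times n}$ is \emph{$\delta$-incompressible} if
$|\langle\Delta,\Psi\rangle|\le\delta\sqrt m\,\|\Psi\|_2$ for all $m\ge1$, $V\in\mathcal V_m$ and $\Psi\in V$.
\end{defn}

Taking $m=1$ shows that such a matrix has $\|\Delta\|_\diamond\le\delta$.

\begin{lem}\label{lem:pilot}
Given $X$, the following hold with probability at least $1-Cn^{-2}$.
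\begin{enumerate}
\item[(a)] The spectral pilot has $\|\Delta\|_\op\le\delta$ and $\gamma_2(\hat F)\le\gamma_2(F)$.
\item[(b)] The residual of the multiscale pilot is $\delta$-incompressible.
\end{enumerate}
\end{lem}

The next two lemmas are deterministic.

\begin{lem}[Second-order counting lemma]\label{lem:second}
For any $\delta>0$, any $\delta$-incompressible $\Delta$ and any form \eqref{eq:B},
\[
|B(\Delta,\Delta)|\le C\delta^2\log(2+1/\delta),
\]
where $C$ is an absolute constant.
\end{lem}

\begin{lem}\label{lem:bias}
Let $\Delta,\hat F$ be symmetric with entries in $[-1,1]$, and let $J\subseteq\mathcal E$, $J\notin\J$.
\begin{enumerate}
\item[(a)] If $\gamma_2(\Delta),\gamma_2(\hat F)\le2\Gamma$, then $|t_J(\Delta,\hat F)|\le(4\Gamma)^{s-g}\|\Delta\|_\op^g$.
\item[(b)] If $R$ contains no $K_4$, then $|t_J(\Delta,\hat F)|\le\|\Delta\|_\op^{\max\{2,g-2\}}$.
\item[(c)] If $\Delta$ is $\delta$-incompressible, then $|t_J(\Delta,\hat F)|\le C\delta^2\log(2+1/\delta)$.
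\end{enumerate}
\end{lem}

\subsection{Main theorems}

\begin{thm}[The girth determines the rate]\label{thm:girth}
For every connected motif $R$ and every $\Gamma\ge1$,
\[
c\,(n^{-1/2}+d^{-g/2})\le\risk(\G_\Gamma)\le C\,(n^{-1/2}+d^{-g/2}).
\]
The upper bound is attained by \eqref{eq:est} with the spectral pilot. The lower bound already holds over the two-block models in $\G_1$.
\end{thm}

\begin{thm}[Arbitrary graphons]\label{thm:all}
Let $R$ be a connected motif.
\begin{enumerate}
\item[(a)] The estimator \eqref{eq:est} with the multiscale pilot gives $\risk(\G)\le C\{n^{-1/2}+d^{-1}\log(2d)\}$.
\item[(b)] If $R$ contains a cycle but no $K_4$, the spectral pilot gives $\risk(\G)\le C\{n^{-1/2}+d^{-\max\{1,\,g/2-1\}}\}$.
\item[(c)] If $R$ contains a diamond, not necessarily induced, then
\[
\risk(\G)\ge c\Big(n^{-1/2}+\min\Big\{\frac1d,\sqrt{\frac n{d^5}}\Big\}\Big).
\]
\end{enumerate}
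\end{thm}

\subsection{Remarks and a comparison with counting}

\begin{remark}
By \eqref{eq:count} and Theorem \ref{thm:girth}, the sample moment is rate-optimal at all sparsity levels exactly when $R$ has at most one cycle. For such motifs \eqref{eq:girth} holds over $\G$ as well. For every other connected motif, the sample moment is inconsistent in a polynomial range of $d$ in which $\hat t$ converges at a polynomial rate.
\end{remark}

\begin{remark}
If $R$ contains a diamond but no $K_4$, as do wheels with at least four spokes, then $\risk(\G)\asymp1/d$ for $d\le n^{1/3}$. For the diamond itself, Theorem \ref{thm:all}(c) is sharp for all $d$: use part (b) when $d\le n^{1/3}$ and \eqref{eq:count} otherwise. Its root-$n$ threshold is therefore $n^{2/5}$ over $\G$ and $n^{1/3}$ over $\G_\Gamma$.
\end{remark}

Table \ref{tab} compares the degrees needed by counting with those needed by the best method.

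\begin{table}[h]
\centering
\caption{Thresholds for $d$. In every row, $\hat t$ is consistent as soon as $d\to\infty$.}\label{tab}
\smallskip
\begin{tabular}{l|cc|cc}\hline
&\multicolumn{2}{c|}{Sample moment}&\multicolumn{2}{c}{Best method, root-$n$ rate}\\
Motif&consistency&root-$n$ rate&over $\G_\Gamma$&over $\G$\\\hline
Triangle&$d\to\infty$&$n^{1/3}$&$n^{1/3}$&$n^{1/3}$\\
Diamond&$n^{1/5}$&$n^{2/5}$&$n^{1/3}$&$n^{2/5}$\\
$K_r$, $r\ge5$&$n^{1-2/(r-1)}$&$n^{1-2/r}$&$n^{1/3}$&in $[n^{2/5},\,n^{1/2}\log n]$\\
$K_{q,q}$, $q\ge4$&$n^{1-2/q}$&$n^{(1-1/q)^2}$&$n^{1/4}$&in $[n^{1/4},\,n^{1/2}]$\\\hline
\end{tabular}
\end{table}

\section{Theoretical and methodological applications}\label{sec:app}

\subsection{Confidence intervals and the root-$n$ threshold}

Let $t_a(x)$ be the integral defining $t(R,f)$ with $x_a$ held at $x$. Let $R_{ab}$ be two copies of $R$ in which node $a$ of the first is identified with node $b$ of the second. The asymptotic variance of $\sqrt n\,U_n$ is
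\begin{equation}\label{eq:xi}
\xi^2(f):=\mathrm{Var}\Big(\sum_{a=1}^rt_a(X_1)\Big)=\sum_{a,b=1}^rt(R_{ab},f)-r^2t(R,f)^2 .
\end{equation}
Define $\hat\xi^2$ by substituting $\hat F$ for $f$ on the right side and taking the maximum with $1/n$.

\begin{thm}\label{thm:ci}
\begin{enumerate}
\item[(a)] Let $\rho\to0$ and $\xi_0>0$. Suppose either that $\mathcal C=\G_\Gamma$, $d\gg n^{1/g}$ and the pilot is spectral, or that $\mathcal C=\G$, $d\gg\sqrt n\log n$ and the pilot is multiscale. Then $\hat t=U_n+o_p(n^{-1/2})$ uniformly over $\mathcal C$, and
\[
\sup_{f\in\mathcal C:\ \xi(f)\ge\xi_0}\ \sup_u\Big|\pr\Big(\frac{\sqrt n\,(\hat t-t(R,f))}{\hat\xi}\le u\Big)-\Phi(u)\Big|\to0,
\]
where $\Phi$ is the standard normal distribution function.
\item[(b)] Let $R$ contain a cycle and let $\alpha<1/2$. There are $\xi_0,c_\alpha>0$ such that every interval with coverage at least $1-\alpha$ on $\{f\in\G_1:\xi(f)\ge\xi_0\}$ has expected length at least $c_\alpha d^{-g/2}$ at some $f$ in this class.
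\end{enumerate}
\end{thm}

Under (a), the interval $\hat t\pm\Phi^{-1}(1-\alpha/2)\,\hat\xi/\sqrt n$ has coverage tending to $1-\alpha$ uniformly, and asymptotically it has the length of the oracle's interval. By (b), the threshold $n^{1/g}$ is not caused by degeneracy.

\subsection{Unknown sparsity}\label{sec:unknown}

Suppose $\rho$ is unknown but $\int f\ge c_0$ for a known $c_0>0$. The identifiable target is then $\rho^st(R,f)$. Let $\hat p$ be the edge density of $A$, and let $\bar\rho$ be the least of $1,\frac12,\frac14,\dots$ that is at least $\min\{1,2\hat p/c_0\}$. Since $\mathrm{Var}(\hat p)\le C\rho^2/n$, we have $\rho\le\bar\rho\le8\rho/c_0$ with probability tending to one. There are boundedly many possible values $\rho'$ of $\bar\rho$ in this range. For each, $(\rho',f\rho/\rho')$ describes the same model, with a graphon in the same class. A union bound shows that $\bar\rho^s\hat t$, computed with $\bar\rho$ in place of $\rho$, attains the rates above in probability, multiplied by $\rho^s$.

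\subsection{Counting motifs from a sample of edges}

Our bounds on $\hat t-U_n$ are conditional on $X$, so they apply to any fixed matrix $F$. Take $F$ to be the adjacency matrix of an arbitrary graph, each edge of which is retained with probability $d/n$. Then $\hat t$ estimates the density of $R$ in the full graph with root mean squared error $O(n^{-1/2}+d^{-1}\log(2d))$. Conversely, drawing the full graph from a graphon and applying Theorem \ref{thm:all}(c) gives a lower bound $c/d$, for motifs containing a diamond, $d\le n^{1/3}$ and $n$ large. For these motifs and $n^{-1/3}\le\varepsilon\le c$, the number of sampled edges needed in the worst case for additive error $\varepsilon$ thus has order between $n/\varepsilon$ and $(n/\varepsilon)\log(1/\varepsilon)$. The usual counting lemma gives $n/\varepsilon^2$.

\section{Discussion}\label{sec:disc}

The rates over $\G_\Gamma$ are complete, but those over $\G$ are not. For large cliques we do not know whether the logarithm is needed, and our bounds differ by a power of $n$ for $d=n^a$ with $1/3<a<1/2$. For motifs with several cycles and no diamond, we only know that the exponent of $1/d$ lies between $\max\{1,g/2-1\}$ and $g/2$.

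The multiscale pilot has exponentially many constraints. We do not know whether \eqref{eq:universal} can be attained in polynomial time for motifs containing $K_4$. Example \ref{ex:gauss} indicates why our spectral argument stops there. We have not optimized $C_0$ or studied either pilot numerically.

Finally, Theorem \ref{thm:ci} is a first-order result. Since $\hat t$ tracks the same noiseless U-statistic as the sample moment, it is natural to ask whether expansions like those of \cite{ZX} hold for $\hat t$ under conditions that depend only on the girth.

\appendix
\section{Supplement: proofs}

We use the usual counting lemma in the following form. Place a matrix with entries in $[-2,2]$ on each edge of a fixed simple graph, and average the product over all node indices. Changing one matrix by $M$ changes the average by at most $C\|M\|_\square$. Indeed, once the other indices are fixed, the remaining factors form a product of bounded functions of the two endpoints. Also, restricting the average to distinct indices changes it by $O(1/n)$.

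\subsection{Proof of Lemma \ref{lem:decomp}}

Condition on $X$ throughout. Given $A^{(1)}$, the entries $Y^{(2)}_{ij}$, $i<j$, are independent, with means
\[
F'_{ij}:=F_{ij}\,\frac{1-A^{(1)}_{ij}}{1-\rho F_{ij}/2}\in[0,2]
\]
and variances at most $2F'_{ij}/\rho\le4/\rho$. Put $F'_{ii}:=F_{ii}$ and $N:=Y^{(2)}-F'$.

Substitute $Y^{(2)}-\hat F=N+(F'-\hat F)$ in \eqref{eq:est} and expand. The terms without $N$ sum to
\[
\bar t:=\sum_{J\in\J}t_J^\circ(F'-\hat F,\hat F).
\]
Every other term corresponds to a pair $\emptyset\ne I\subseteq J\in\J$ and has the form $\sum_{I'}w_{I'}\prod_{e\in I'}N_e$. Here $I'$ ranges over the at most $n^{v(I)}$ copies of $I$ in $K_n$, and the coefficients are functions of $A^{(1)}$ with $|w_{I'}|\le Cn^{-v(I)}$. Distinct products are conditionally orthogonal. The term therefore has second moment at most
\[
Cn^{-v(I)}\rho^{-|I|}=Cn^{|I|-v(I)}d^{-|I|}.
\]
Either $I$ is a forest, and this is at most $C/(nd)$, or $I$ is a cycle, and it is at most $Cd^{-g}$. Hence $\ep(\hat t-\bar t)^2\le C(1/(nd)+d^{-g})$.

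The entries of $F'-F$ above the diagonal are independent and centered. They are bounded by one and have variances at most $\rho$. Since $d\ge1$, Bernstein's inequality and a union bound over $4^n$ pairs of sign vectors give $\|F'-F\|_\square\le C\sqrt{\rho/n}$ with probability at least $1-e^{-n}$. As $n^{-2}\le\rho/n$, it follows that $\ep\|F'-F\|_\square^2\le C\rho/n$. Finally, the counting lemma and \eqref{eq:expand} give
\[
\bar t=U_n-\sum_{J\notin\J}t_J(\Delta,\hat F)+O\big(\|F'-F\|_\square+1/n\big).
\]
This proves the lemma.\qed

\subsection{Proof of Lemma \ref{lem:pilot}}

(a) We use Theorem 2.1 of Le, Levina and Vershynin \cite{LLV}. It concerns a graph with independent edges of probabilities $p_{ij}$, with $d_0:=\max np_{ij}$, and gives the following with probability at least $1-n^{-2}$. If the edges at any set of at most $10n/d_0$ nodes are deleted, leaving maximum degree $d'$, then the new adjacency matrix is within $C(\sqrt{d_0}+\sqrt{d'})$ of the original mean matrix in the unnormalized spectral norm.

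For $A^{(1)}$ we have $d_0\le d$. Let $k:=\lceil n/d\rceil$. If $k$ nodes all have degree greater than $20d$, they meet more than $10dk$ edges. For a fixed set of $k$ nodes, the expected number of such edges is at most $dk/2$. By Chernoff's bound the event has probability at most $(e/20)^{10dk}\le e^{-10n}$. A union bound shows that at most $n/d$ nodes are trimmed, except with probability $e^{-n}$.

The mean of $Y^{(1)}$ is $F$ with its diagonal removed. So with the stated probability,
\[
\|F-2\tilde A/\rho\|_\op\le Cd^{-1/2}+1/n\le\delta/2 .
\]
Then $F$ is feasible, and both claims follow.

(b) For $m\le n$, there are at most $2^{5nm}$ spaces in $\mathcal V_m$, each of dimension at most $m^2+2nm\le3nm$. Hence $|\mathcal T_m|\le e^{11nm}$. Put $u:=\delta\sqrt m$ and fix $T\in\mathcal T_m$, so that $\|T\|_2\le u$ and $|T_{ij}|\le1$.

The diagonal contributes at most $1/n\le u^2/10$ to $|\langle Y^{(1)}-F,T\rangle|$. The rest is
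\[
n^{-2}\sum_{i<j}(Y^{(1)}_{ij}-F_{ij})(T_{ij}+T_{ji}).
\]
Its summands are independent, centered and bounded by $4/(nd)$, and its variance is at most $4u^2/(nd)$. By Bernstein's inequality it exceeds $u^2/10$ in absolute value with probability at most $2\exp(-ndu^2/900)=2\exp(-C_0nm/900)$. For large $C_0$, a union bound shows that $F$ satisfies \eqref{eq:tests} with probability at least $1-e^{-n}$. On that event,
\begin{equation}\label{eq:passed}
|\langle\Delta,T\rangle|\le2\delta^2m/5\qquad\text{for all }m\le n\text{ and }T\in\mathcal T_m .
\end{equation}

Suppose the orthogonal projection of $\Delta$ on some $V\in\mathcal V_m$, $m\le n$, has norm greater than $u$. A net point $\Psi$ within $1/4$ of its direction has $\langle\Delta,\Psi\rangle>3u/4$. Since $|y-\clip(y)|\le y^2/4$ for real $y$, and $|\Delta_{ij}|\le1$,
\[
\langle\Delta,\clip(u\Psi)\rangle>\tfrac34u^2-\tfrac14u^2=\tfrac12u^2 .
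\]
This contradicts \eqref{eq:passed}. For $m>n$ there is nothing to prove, because $\|\Delta\|_2\le1\le\delta\sqrt m$.\qed

\subsection{Proof of Lemma \ref{lem:second}}

Call a space of the form $\mathrm{span}\{(a_ib_j)\otimes(a_i'b_j'):i,j\le m\}$, built from sign vectors, an \emph{$m$-space}.

\emph{Step 1: a substitute for orthogonal projection.} We claim that for every $m$-space $V$ there is a matrix $P$ with
\begin{equation}\label{eq:sub}
\Delta-P\perp V,\qquad\|P\|_2\le\delta\sqrt m,\qquad\|P\|_\diamond\le2\delta .
\end{equation}
The orthogonal projection has the first two properties but need not have the third.

Call $c\otimes v$ and $v\otimes c$ \emph{atoms} when $c$ is a sign vector and $\|v\|\le1$. The norm $\|\cdot\|_*$ dual to $\|\cdot\|_\diamond$ has the convex hull of the atoms as its unit ball. Let $\Psi\in V$, take any decomposition $\Psi=\Psi_1+\Psi_2$, and put $\theta:=\|\Psi_2\|_*$. Then $\Psi_2=\theta\,\ep Z$ for a random atom $Z$, and $\|Z\|_2\le1$. The average of $m$ independent copies of $Z$ has mean squared distance at most $1/m$ from $\ep Z$. So some $\Psi_2'$, equal to $\theta$ times an average of $m$ atoms, satisfies $\|\Psi_2-\Psi_2'\|_2\le\theta/\sqrt m$.

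The matrix $\Psi-\Psi_2'$ lies in a space of the form \eqref{eq:space}. By incompressibility,
\[
\langle\Delta,\Psi\rangle=\langle\Delta,\Psi-\Psi_2'\rangle+\langle\Delta,\Psi_2'\rangle
\le\delta\sqrt m\Big(\|\Psi_1\|_2+\frac\theta{\sqrt m}\Big)+\delta\theta .
\]
Thus, on $V$, the functional $\langle\Delta,\cdot\rangle$ is dominated by
\[
p(\Psi):=\inf_{\Psi=\Psi_1+\Psi_2}\big\{\delta\sqrt m\,\|\Psi_1\|_2+2\delta\|\Psi_2\|_*\big\},
\]
which is a norm on the space of all matrices. By the Hahn--Banach theorem, the functional extends from $V$ to some $\langle P,\cdot\rangle\le p$. This $P$ satisfies \eqref{eq:sub}.

\emph{Step 2: two independent sequences of spaces.} The form $B$ is affine in each entry of each $G^k$, so we may assume all these entries are $\pm1$. Write $H(x,y,z,w):=G^1_{xz}G^2_{yz}G^3_{xw}G^4_{yw}$. Draw indices $x_i,y_i,z_i,w_i$, $i\ge1$, independently and uniformly from $\{1,\dots,n\}$, and put
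\[
V_m:=\mathrm{span}\{H(\cdot,\cdot,z_i,w_j):i,j\le m\},\qquad
V'_m:=\mathrm{span}\{H(x_i,y_j,\cdot,\cdot):i,j\le m\}.
\]
These are increasing sequences of $m$-spaces. For $V'_m$, for instance, take $a_i,b_j,a_i',b_j'$ to be the rows $G^1_{x_i\cdot},G^2_{y_j\cdot},G^3_{x_i\cdot},G^4_{y_j\cdot}$.

Choose $P_m$ as a function of $V_m$, and $Q_m$ as a function of $V'_m$, satisfying \eqref{eq:sub} for the respective space. Let $m_*\ge1$ be the least power of two with $m_*\ge\delta^{-2}$. We may take $P_{m_*}=Q_{m_*}=\Delta$. Summing over $m=1,2,4,\dots$ below $m_*$ gives
\begin{equation}\label{eq:tele}
B(\Delta,\Delta)=B(P_1,Q_1)+\sum_m\big\{B(P_{2m},Q_{2m}-Q_m)+B(P_{2m}-P_m,Q_m)\big\}.
\end{equation}
The first term is at most $\|P_1\|_2\|Q_1\|_2\le\delta^2$ in absolute value.

\emph{Step 3: each scale contributes $O(\delta^2)$.} Put $P:=P_{2m}$ and
\[
\Theta_{zw}:=\frac1{n^2}\sum_{x,y}P_{xy}H(x,y,z,w),\qquad
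\hat\Theta_{zw}:=\frac1{m^2}\sum_{i,j\le m}P_{x_iy_j}H(x_i,y_j,z,w).
\]
We have $\hat\Theta\in V'_m$, while $Q_{2m}-Q_m\perp V'_m$. Therefore
\[
|B(P,Q_{2m}-Q_m)|=|\langle\Theta-\hat\Theta,Q_{2m}-Q_m\rangle|\le3\delta\sqrt m\,\|\Theta-\hat\Theta\|_2 .
\]
The matrix $P$ is independent of the $x_i$ and $y_j$. Given $P$, the entry $\hat\Theta_{zw}$ is thus a two-sample U-statistic with mean $\Theta_{zw}$. Its kernel is $P_{xy}a_xb_y$, where the sign vectors $a,b$ depend on $(z,w)$. Hoeffding's decomposition bounds its variance by
\[
\frac{\|Pb\|^2+\|P^Ta\|^2}m+\frac{\|P\|_2^2}{m^2}\le\frac{8\delta^2}m+\frac{2\delta^2m}{m^2}=\frac{10\delta^2}m .
\]
Averaging over $(z,w)$ gives $\ep\|\Theta-\hat\Theta\|_2^2\le10\delta^2/m$. Hence $\ep|B(P_{2m},Q_{2m}-Q_m)|\le10\delta^2$.

The same bound holds for $B(P_{2m}-P_m,Q_m)$. Exchange the roles of $(x,y)$ and $(z,w)$, and use that $Q_m$ is independent of the $z_i,w_j$ and that $P_{2m}-P_m\perp V_m$. Taking expectations in \eqref{eq:tele} yields $|B(\Delta,\Delta)|\le\delta^2(1+20\log_2m_*)$.\qed

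\subsection{Proof of Lemma \ref{lem:bias}}

The set $J$ contains a cycle and at least one further edge. We first find in $J$ a union $L$ of node-disjoint paths with $g$ edges in total. If the cycle is longer than $g$, take a path inside it. Otherwise it has length $g$ and so has no chord in $R$. The further edge then meets it in at most one node. Add that edge and remove one edge of the cycle, chosen at the meeting node if there is one.

We also note a bound for paths. If $\Delta$ is placed on the edges of a path of length $k$, and weights in $[-1,1]$ on its nodes, the average is at most $\|\Delta\|_\op^k$ in absolute value. This holds because multiplication by a weight is a contraction for $\|\cdot\|$.

(a) By Grothendieck's inequality in its dual form (see \cite{SS}), every real matrix can be written as $M=\sum_k\theta_k\,a_k\otimes b_k$, with sign vectors $a_k,b_k$ and $\sum_k|\theta_k|\le2\gamma_2(M)$. Apply this to each of the $s-g$ factors outside $L$. Then $t_J(\Delta,\hat F)$ becomes a linear combination, of total weight at most $(4\Gamma)^{s-g}$, of averages involving only the edges of $L$ and signs on the nodes. Each average factorizes over the paths of $L$ and is at most $\|\Delta\|_\op^g$ in absolute value.

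(c) Since $g\ge3$, the set $L$ contains two disjoint edges. Fix the indices of the other $r-4$ nodes. Apart from the two factors $\Delta$, what remains consists of factors on the four cross pairs, functions of one index, and constants. The last two kinds can be absorbed into the cross factors, where an absent edge has factor one. So $t_J(\Delta,\hat F)$ is an average of quantities $B(\Delta,\Delta)$, and Lemma \ref{lem:second} applies.

(b) Make the same reduction. One of the four cross pairs is now not an edge of $R$, and by the symmetry of $\Delta$ we may assume it is $(x,w)$. Absorb the functions of one index into $G^1,G^2,G^4$, so that $G^3\equiv1$. Then
\[
B(\Delta,\Delta)=\frac1{n^2}\sum_{y,z}G^2_{yz}\Big(\frac1n\sum_x\Delta_{xy}G^1_{xz}\Big)\Big(\frac1n\sum_w\Delta_{zw}G^4_{yw}\Big).
\]
Each bracket, as a matrix in $(y,z)$, has $\|\cdot\|_2$-norm at most $\|\Delta\|_\op$. The Cauchy--Schwarz inequality gives the exponent $2$. For the exponent $g-2$, take a path with $g-2$ edges in $J$. It has no chord in $R$. Fix all the other indices and use the bound for paths.\qed

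\subsection{Upper bounds in Theorems \ref{thm:girth} and \ref{thm:all}}

If $f\in\G_\Gamma$, then $\gamma_2(F)\le\Gamma$. On the event of Lemma \ref{lem:pilot}(a), both $\hat F$ and $\Delta$ therefore have $\gamma_2$-norm at most $2\Gamma$. Outside the events of Lemma \ref{lem:pilot}, which fail with probability $O(n^{-2})$, each discarded term is bounded by one. Lemmas \ref{lem:decomp} and \ref{lem:bias} now give
\begin{equation}\label{eq:oracle}
\ep[(\hat t-U_n)^2\mid X]\le C\Big(\frac1{nd}+\frac\rho n+\varepsilon_d^2\Big).
\end{equation}
Here $\varepsilon_d$ is $d^{-g/2}$ in Theorem \ref{thm:girth}, $d^{-1}\log(2d)$ in Theorem \ref{thm:all}(a), and $d^{-\max\{1,g/2-1\}}$ in Theorem \ref{thm:all}(b). Since $\ep(U_n-t(R,f))^2\le C/n$, the three upper bounds follow.\qed

\subsection{A comparison lemma}

Let $\sigma_i,\tau_i$, $i\le n$, be independent uniform signs. For a pair $e=ij$ put $\sigma_e:=\sigma_i\sigma_j$ and $\tau_e:=\tau_i\tau_j$. Let $\pr_1$ be the marginal law of the graph whose edges, given the signs, are independent with probabilities
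\[
\rho\,(q_e+w_e),\qquad w_e:=a_e\sigma_e+b_e\tau_e+c_e\sigma_e\tau_e ,
\]
for deterministic numbers $q_e,a_e,b_e,c_e$. Let $\pr_0$ be the law obtained by setting all $c_e=0$, and $\mathbb Q$ the law obtained by setting all $w_e=0$. We assume that all these edge probabilities lie in $[0,1]$.

\begin{lem}\label{lem:tv}
Suppose that $q_e\in[\frac14,\frac34]$, $|a_e|,|b_e|\le\lambda$ and $|c_e|\le\lambda^2$, and that $\{e:c_e\ne0\}$ contains no triangle. If $\beta:=d\lambda^2\le1/800$, then the total variation distances satisfy
\[
\TV(\pr_0,\mathbb Q)\le C\beta^{3/2},\qquad
\TV(\pr_1,\pr_0)\le C\big(\lambda^4\beta^2+\lambda\beta^{5/2}n^{-1/2}\big).
\]
\end{lem}

\begin{proof}
Let $\chi_e$ be $A_e$ standardized under $\mathbb Q$. The products $\prod_{e\in S}\chi_e$, over sets of pairs $S$, are orthonormal in $L^2(\mathbb Q)$. Put $\kappa_e:=\{\rho/(q_e(1-\rho q_e))\}^{1/2}$, so that $\kappa_e^2\le6\rho$. Then
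\[
\frac{d\pr_1}{d\mathbb Q}=\ep_{\sigma,\tau}\prod_e(1+\kappa_ew_e\chi_e)=\sum_S\mu_1(S)\prod_{e\in S}\kappa_e\chi_e,
\qquad\mu_1(S):=\ep\prod_{e\in S}w_e .
\]
Define $\mu_0(S)$ in the same way for $\pr_0$.

Let $S$ have $k\ge1$ edges and cover $v$ nodes. Expand $\mu_1(S)$ over the $3^k$ colorings of $S$ by the letters $a,b,c$. A coloring contributes zero if some node has degree one, or has degree two with edges of different colors. So only sets of minimum degree at least two matter. For these, $k\ge v\ge3$ and $|\mu_0(S)|\le(3\lambda)^k$. The difference $\mu_1(S)-\mu_0(S)$ collects the colorings that use $c$. There are two cases.
\begin{itemize}
\item If $k=v$, then $S$ is a disjoint union of cycles, each of one color. A cycle of color $c$ needs at least four edges. Hence only $k\ge4$ contributes, and $|\mu_1(S)-\mu_0(S)|\le\lambda^4(3\lambda)^k$.
\item If $k>v$, then $k\ge5$ and $|\mu_1(S)-\mu_0(S)|\le\lambda(3\lambda)^k$.
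\end{itemize}
For $v\le\min\{k,n\}$, the number of sets $S$ is at most
\[
\binom nv\binom{v^2}k\le\Big(\frac{en}v\Big)^v\Big(\frac{ev^2}k\Big)^k\le e^{2k}n^k\Big(\frac vn\Big)^{k-v}.
\]
Multiplying by $(6\rho)^k(3\lambda)^{2k}=(54\beta/n)^k$ gives at most $(400\beta)^k(v/n)^{k-v}$. The last factor is at most one, and at most $k/n$ when $k>v$. By Parseval's identity,
\begin{align*}
\Big\|\frac{d\pr_0}{d\mathbb Q}-1\Big\|_{L^2(\mathbb Q)}^2&\le\sum_{k\ge3}k(400\beta)^k,\\
\Big\|\frac{d\pr_1}{d\mathbb Q}-\frac{d\pr_0}{d\mathbb Q}\Big\|_{L^2(\mathbb Q)}^2&\le\lambda^8\sum_{k\ge4}(400\beta)^k+\frac{\lambda^2}n\sum_{k\ge5}k^2(400\beta)^k .
\end{align*}
The total variation distances are bounded by these norms.
\end{proof}

We use Le Cam's two-point bound. If two graphons in $\mathcal C$ generate laws within total variation $1/2$, and their moments differ by $\varepsilon$, then $\risk(\mathcal C)\ge\varepsilon/4$.

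\subsection{Lower bound in Theorem \ref{thm:girth}}\label{sec:lower1}

The graphon $\mathbf 1\{x\le p\}\mathbf 1\{y\le p\}$ lies in $\G_1$ and has moment $p^r$. Its network depends on $p$ only through $n$ independent Bernoulli$(p)$ variables. Comparing $p=1/2$ with $p=1/2+c/\sqrt n$ gives $\risk(\G_1)\gtrsim n^{-1/2}$.

Now let $R$ contain a cycle. Let $\sigma(x)$ equal $1$ on one half of $[0,1]$ and $-1$ on the other, and put
\[
f_0:=\tfrac12,\qquad f_1(x,y):=\tfrac12+\lambda\sigma(x)\sigma(y),\qquad\lambda:=\sqrt{\beta/d}.
\]
Both graphons lie in $\G_1$. By Lemma \ref{lem:tv}, their laws are within $C\beta^{3/2}\le1/2$ if $\beta$ is a small constant. Call an edge set \emph{even} if all its degrees are even. Then
\[
t(R,f_1)=\sum_{S\subseteq\mathcal E\text{ even}}2^{|S|-s}\lambda^{|S|}\ge t(R,f_0)+2^{g-s}\lambda^g .
\]
Hence $\risk(\G_1)\gtrsim d^{-g/2}$.\qed

\subsection{Proof of Theorem \ref{thm:all}(c)}

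The term $n^{-1/2}$ was obtained above. For the other term, put
\[
D:=\Big\lceil C_1\max\big\{d,\sqrt{d^5/n}\big\}\Big\rceil,\qquad\lambda:=D^{-1/2},
\]
where $C_1$ is a large constant depending on $R$. We construct two graphons whose laws are close and whose moments differ by at least $c/D$.

\emph{Step 1: construction.} Cut $[0,1]$ into $2^{2D+1}$ equal blocks. In this way each node receives, independently and uniformly, one of two sides and two vectors $\sigma,\tau\in\{\pm1\}^D$. Let $\omega(x,y)$ indicate that $x$ and $y$ are on different sides. For $0\le k\le D$ define the kernels
\[
Z_k:=\prod_{j\le k}(1+\ii\lambda h_j),\qquad M_k:=\operatorname{Im}Z_k,
\qquad\text{where }h_j(x,y):=\sigma_j(x)\sigma_j(y).
\]
Define $h_j',Z_k',M_k'$ in the same way from $\tau$. Every subproduct of $Z_D$ has modulus at most $(1+1/D)^{D/2}<2$. Also $M_0=0$ and
\begin{equation}\label{eq:incr}
M_k-M_{k-1}=\lambda h_k\operatorname{Re}Z_{k-1}.
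\end{equation}
With $\eta:=1/48$, and all products taken pointwise, put
\[
f_0:=\tfrac12+\eta(M_D+M_D'),\qquad f_1:=f_0+\eta\,\omega M_DM_D' .
\]

\emph{Step 2: the moments differ.} For $I\subseteq\mathcal E$, write $t(I,\cdot)$ for the integral of a kernel's product over the edges in $I$. Let $I\neq\emptyset$, let $\epsilon_e$, $e\in I$, be independent uniform signs, and put $\epsilon_S:=\prod_{e\in S}\epsilon_e$. On each edge $e$ use the identity $M_D=\ii^{-1}\ep_\epsilon[\epsilon_e\prod_j(1+\ii\epsilon_e\lambda h_j)]$. Since the $D$ coordinates are independent,
\[
t(I,M_D)=\ii^{-|I|}\,\ep_\epsilon\Big[\epsilon_I\Big(\sum_{S\subseteq I\text{ even}}(\ii\lambda)^{|S|}\epsilon_S\Big)^D\Big].
\]
The inner sum is $1-\ii\lambda^3\sum_T\epsilon_T+O(\lambda^4)$, where $T$ ranges over the triangles in $I$. As $D=\lambda^{-2}$, its $D$th power is $1-\ii\lambda\sum_T\epsilon_T+O(\lambda^2)$. Therefore
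\begin{equation}\label{eq:tri}
t(I,M_D)=\lambda\,\mathbf 1\{I\text{ is a triangle}\}+O(\lambda^2).
\end{equation}
Expand $t(R,f_1)$ according to the sets $I$ and $I'$ of edges that carry $M_D$ and $M_D'$. The terms with $I\cap I'=\emptyset$ sum to $t(R,f_0)$. By independence,
\[
t(R,f_1)-t(R,f_0)=2^{-s}\sum_{I\cap I'\ne\emptyset}(2\eta)^{|I\cup I'|}\,t(I\cap I',\omega)\,t(I,M_D)\,t(I',M_D').
\]
By \eqref{eq:tri}, a term is $O(\lambda^3)$ unless $I$ and $I'$ are both triangles. If they are the same triangle, then $t(I,\omega)=0$. Otherwise they form a diamond, $t(I\cap I',\omega)=1/2$, and the term is a positive constant times $\lambda^2$, up to $O(\lambda^3)$. Since $R$ contains a diamond, the difference is at least $c/D$ once $C_1$ is large.

\emph{Step 3: the laws are close.} We pass from $f_0$ to $f_1$ in $D^2$ steps. For $1\le k\le D$ and $0\le l\le D$, put
\[
f_{k,l}:=f_0+\eta\,\omega\big\{M_{k-1}M_D'+(M_k-M_{k-1})M_l'\big\}.
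\]
Then $f_{1,0}=f_0$, $f_{k,D}=f_{k+1,0}$ for $k<D$, and $f_{D,D}=f_1$. All these graphons take values in $[\frac14,\frac34]$, because they differ from $\frac12$ by at most $12\eta$.

Fix $k,l\ge1$. Condition on all latent information except the $k$th coordinate of $\sigma$ and the $l$th coordinate of $\tau$ at each node. Now $M_{k-1}$ and $M'_{l-1}$ are fixed. Both $M_D$ and $M_k-M_{k-1}$ are affine in $h_k$ with slope at most $2\lambda$ in absolute value, and the same holds for $M_D'$ in $h_l'$. On each pair $e$ we thus have, by \eqref{eq:incr},
\[
f_{k,l-1}=q_e+a_eh_k+b_eh_l',\qquad f_{k,l}=f_{k,l-1}+c_eh_kh_l',
\]
where
\[
|a_e|,|b_e|\le6\eta\lambda,\qquad c_e=\eta\lambda^2\,\omega\operatorname{Re}Z_{k-1}\operatorname{Re}Z'_{l-1}.
\]
The number $q_e$ is an average of values of $f_{k,l-1}$, so it lies in $[\frac14,\frac34]$. Moreover $|c_e|\le\lambda^2$, and $c_e$ is supported on a bipartite graph. Lemma \ref{lem:tv} applies with $\beta=d/D\le1/C_1$.

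By convexity of total variation, the bound of that lemma also holds after we average over the conditioning. Summing over the $D^2$ steps, the laws generated by $f_0$ and $f_1$ are within
\[
CD^2\big(\lambda^4\beta^2+\lambda\beta^{5/2}n^{-1/2}\big)
=C\Big(\frac{d^2}{D^2}+\frac1D\sqrt{\frac{d^5}n}\Big)\le\frac{2C}{C_1}\le\frac12 .
\]
The two-point bound gives $\risk(\G)\ge c/D$.\qed

\subsection{Proof of Theorem \ref{thm:ci}}

(a) Under either set of conditions, the right side of \eqref{eq:oracle} is $o(1/n)$ uniformly in $f$. Hoeffding's decomposition gives
\[
U_n-t(R,f)=\frac1n\sum_{i=1}^n\Big\{\sum_{a=1}^rt_a(X_i)-r\,t(R,f)\Big\}+\text{remainder},
\]
where the remainder has second moment $O(n^{-2})$. The summands are bounded by $r$ and have variance $\xi^2(f)\ge\xi_0^2$. The Berry--Esseen theorem therefore gives uniform asymptotic normality.

By Lemma \ref{lem:pilot}, $\|\Delta\|_\square\le\delta\to0$ with probability tending to one. The counting lemma then shows that $t(R',\hat F)-t(R',f)\to0$ in probability, uniformly in $f$, for every fixed graph $R'$. By \eqref{eq:xi}, $\hat\xi^2$ is uniformly consistent. Slutsky's lemma completes the proof.

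(b) Take $f_0,f_1$ from Section \ref{sec:lower1}, with $\beta$ so small that their laws are within $(1-2\alpha)/2$ in total variation. Let $f_j^*(x,y):=f_j(2x,2y)$ on $[0,\frac12]^2$, and zero elsewhere. This isolates each node independently with probability $1/2$. It therefore does not increase total variation, it preserves membership of $\G_1$, and it multiplies both moments by $2^{-r}$.

Under $f_j^*$, the variable $\sum_at_a(X_1)$ vanishes with probability $1/2$ and has mean at least $r2^{-r-s}$. So $\xi(f_j^*)\ge\xi_0:=r2^{-r-s-1}$. Under $f_0^*$, a valid interval contains both moments with probability at least $1-2\alpha-(1-2\alpha)/2=(1-2\alpha)/2$. The moments differ by at least $2^{g-s-r}(\beta/d)^{g/2}$, which proves the claim.\qed

\end{document}
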